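\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\ee}{\mathrm{e}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
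\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}

\title[Siegel cusp forms in large genus]{Siegel cusp forms in large genus \\ and the geometric genus of $\mathcal{A}_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the asymptotic dimension of the space of \emph{Siegel cusp forms} for $\Sp_{2g}(\Z)$ as the \emph{genus} $g$ tends to infinity. The formula is uniform in all weights $k_1\geq\dots\geq k_g\geq g+1$, and its relative error is at most $(C/g)^g$. In particular, the geometric genus of the moduli space of principally polarized abelian varieties is asymptotic to $2^{1-g}\prod_{i=1}^g|\zeta(1-2i)|$.

The main step is a bound, uniform in the rank, for the contributions of the inertia strata to the Euler characteristic of a split classical group over $\Z$. The holomorphic forms are then isolated by means of Arthur's classification.
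\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

\subsection{Main result}
Let $S_{\bk}$ be the space of Siegel cusp forms for $\Sp_{2g}(\Z)$ with values in the representation of $\GL_g$ of highest weight $\bk=(k_1\geq\dots\geq k_g)$. It vanishes unless $\sum k_i$ is even. For $k_g\geq g+1$, let $V_{\bk}$ be the irreducible representation of $\Sp_{2g}$ of highest weight $(k_i-g-1)_i$, and put
\[
 \M(\bk):=2^{1-g}\prod_{i=1}^{g}|\zeta(1-2i)|\cdot\dim V_{\bk}.
\]

\begin{maintheorem}
There is an absolute constant $C$ such that
\[
 \left|\frac{\dim S_{\bk}}{\M(\bk)}-1\right|\leq\Big(\frac{C}{g}\Big)^{g}
\]
for all $g\geq1$ and all $k_1\geq\dots\geq k_g\geq g+1$ with $\sum k_i$ even.
\end{maintheorem}

For scalar weights $k\geq g+1$ with $gk$ even, this says that
\[
 \dim S_k\sim 2^{1-g}\prod_{i=1}^{g}|\zeta(1-2i)|\prod_{1\leq i\leq j\leq g}\frac{2k-i-j}{i+j}\qquad(g\to\infty),
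\]
uniformly in $k$. The forms of weight $g+1$ are the canonical forms on the moduli space $\Ag$ of principally polarized abelian varieties. We therefore obtain the asymptotics of its geometric genus, whose logarithm is $g^2\log g+O(g^2)$. The arithmetic genus and the $L^2$ Hodge numbers are treated in Section~\ref{s:4}.

The proof uses J.~Arthur's endoscopic classification \cite{Arthur13}, in the form of Theorem~\ref{t:arthur} below. That work in turn relies on the twisted weighted fundamental lemma; see \cite{AGIKMS} for a discussion of its prerequisites. Our estimate for Euler characteristics, Theorem~\ref{t:euler}, does not use the classification. We do not optimize $C$, and we do not treat weights with $k_g\leq g$.

\subsection{Dimension formulas for Siegel modular forms}
Much is known when $g$ is fixed. The leading term of $\dim S_k$ as $k\to\infty$ comes from Hirzebruch--Mumford proportionality \cite{Mumford}, and Y.-S.~Tai used it to show that $\Ag$ is of general type for $g\geq9$ \cite{Tai}. Limit multiplicity theorems with error terms are available for any fixed group \cite{ShinTemplier}. Their constants depend on the group, and they require the weight or the level to be large. They give no information in weight $g+1$ and level one, where E.~Freitag had constructed nonzero forms for $24\mid g$ by theta series \cite{Freitag}.

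Exact formulas in level one go back to Igusa for $g=2$ and Tsuyumine for $g=3$. After the work of G.~Chenevier and D.~Renard \cite{ChenevierRenard}, O.~Ta\"ibi gave an algorithm for every $g$ and carried it out for $g\leq7$ \cite{Taibi}. Chenevier and Ta\"ibi extended these computations and determined the scalar cusp forms of weight at most $13$ in all genera \cite{ChenevierTaibi}. In arbitrary genus, S.~Wakatsuki found a closed formula in scalar weights $k>g+1$ for the principal congruence subgroups of level at least $3$, which are torsion free \cite{Wakatsuki}. To our knowledge, no asymptotic formula in the genus was known in level one.

The closest work to ours is \cite{Taibi}. We take from it the strategy of computing an $L^2$ Euler characteristic geometrically, as in \cite{Arthur89}, and then removing the lifts by induction over all split classical groups. What is new is that every step is estimated uniformly in the rank. The main difficulty is the \emph{torsion}. The orbifold $\Ag$ has a growing number of inertia strata, and their contributions involve orbital integrals at ramified primes as large as $2g+1$.

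The dominance of the untwisted sector is known in other settings: for moduli of curves by Harer and Zagier \cite{HarerZagier}, and for moduli of graphs by Borinsky and Vogtmann \cite{BV}. Bannai proved a related statement for definite unimodular lattices by comparing mass formulas \cite{Bannai}. We also compare masses, but we never evaluate a ramified local density. We bound it by the degree of a conjugacy class, following an idea of Oesterl\'e \cite{Oesterle}.

\subsection{Contents of the paper}
In Section~\ref{s:1} we state the estimate for Euler characteristics as Theorem~\ref{t:euler}. Proposition~\ref{p:reduction} shows that it implies the Main Theorem.

Section~\ref{s:2} recalls three formulas for Euler characteristics of arithmetic groups. They are used in Section~\ref{s:3} to prove Theorem~\ref{t:euler}.

Section~\ref{s:4} contains the applications to $\Ag$.

Throughout, $C$ denotes an absolute constant which may change from one occurrence to the next. All implied constants are absolute.

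\section{Euler characteristics, parameters and cusp forms}\label{s:1}

\subsection{Masses and Euler characteristics}
Let $G\subset\GL_N$ be one of the split groups
\[
 \Sp_{2n},\qquad \SO_{2n+1},\qquad \SO_{2n}\quad(n\neq1)
\]
over $\Z$, attached to the standard symplectic form or to the quadratic forms $z^2+\sum x_iy_i$ and $\sum x_iy_i$. Put $\Gamma=G(\Z)$. If $d_1,\dots,d_n$ are the degrees of the Weyl group, the \emph{mass} of $G$ is
\[
 m(G):=\prod_{i=1}^n\frac{(d_i-1)!\,\zeta(d_i)}{(2\pi)^{d_i}}.
\]
By the functional equation, $m(\Sp_{2n})=2^{-n}\prod_{i=1}^n|\zeta(1-2i)|$. Set $l_j=2j-1$ in the first two series and $l_j=2j-2$ in the third. Then $G$ has $l_1+\dots+l_n$ positive roots, and the list of degrees gives
\begin{equation}\label{e:mass}
 C^{-n}\prod_{j=1}^n\frac{l_j!}{(2\pi)^{l_j}}\ \leq\ m(G)\ \leq\ C^{n}\prod_{j=1}^n\frac{l_j!}{(2\pi)^{l_j}}.
\end{equation}

For an algebraic representation $V$ of $G$, let $e(\Gamma,V)$ be the Euler characteristic of $H^*(\Gamma,V)$. The group $G(\R)$ has discrete series unless $G=\SO_{2n}$ with $n$ odd. When it does, the $L^2$-cohomology $H^*_{(2)}(\Gamma,V)$ of the locally symmetric space is finite dimensional and is computed by the discrete spectrum \cite{BorelCasselman}. Its Euler characteristic is denoted by $e_{(2)}(\Gamma,V)$.

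\begin{theorem}\label{t:euler}
Assume that $n\geq1$ and that $G(\R)$ has discrete series. Let $V$ be irreducible.
\begin{itemize}
 \item[(i)] $|e_{(2)}(\Gamma,V)|\leq C^n\,m(G)\dim V$.
 \item[(ii)] If $G=\Sp_{2n}$ and $-1$ acts trivially on $V$, then $e(\Gamma,V)$ and $e_{(2)}(\Gamma,V)$ are both equal to
 \[
 2\prod_{i=1}^n\zeta(1-2i)\cdot\dim V\cdot\big(1+O((C/n)^n)\big).
 \]
\end{itemize}
\end{theorem}

This is proved in Section~\ref{s:3}.

\subsection{Arthur parameters in level one}
We index the groups and their weights by a single object.

\begin{definition}
A \emph{weight set} is a finite nonempty set $E=-E$ contained in $\Z$ or in $\frac12+\Z$. Its \emph{rank} $n$ is the number of its positive elements $\tau_1>\dots>\tau_n$. We put $G_E=\Sp_{2n}$ if $0\in E$, $G_E=\SO_{2n+1}$ if $E\subset\frac12+\Z$, and $G_E=\SO_{2n}$ otherwise. The irreducible representation of $G_E$ with infinitesimal character $\tau$ is denoted by $V_E$.
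\end{definition}

For example, $V_{\bk}=V_E$ for $E=\{0\}\cup\{\pm(k_i-i)\}$. Define
\[
 \Pi(E):=\prod_{\{a,b\}}\frac{|a-b|}{2\pi}.
\]
The product is over the two-element subsets of $E$, taken up to $\{a,b\}\sim\{-a,-b\}$, and the subsets $\{a,-a\}$ are omitted if $E\subset\Z$. The numbers $|a-b|$ are exactly the values of the positive coroots of $G_E$ on $\tau$. The denominator in Weyl's dimension formula is $\prod(d_i-1)!$, so for $G_E\neq\SO_2$
\begin{equation}\label{e:weyl}
 m(G_E)\dim V_E=(2\pi)^{-n}\prod_{i=1}^n\zeta(d_i)\cdot\Pi(E).
\end{equation}

For a weight set $F$ and an integer $r\geq1$, let $F[r]$ be the multiset union of the strings $\{w-\frac{r-1}2,\,w-\frac{r-3}2,\dots,w+\frac{r-1}2\}$, $w\in F$. A \emph{parameter} for $E$ is an unordered formal sum
\[
 \psi=\pi_1[r_1]\oplus\dots\oplus\pi_s[r_s].
\]
Here $\pi_i$ is a self-dual cuspidal automorphic representation of $\PGL_{|F_i|}$ over $\Q$, unramified at every prime, whose infinitesimal character is a weight set $F_i$. We require $E=\bigsqcup_i F_i[r_i]$ as multisets. The parameter is \emph{cuspidal} if $s=r_1=1$. Write
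\[
 A(E)=A^0(E)+A'(E)
\]
for the number of parameters for $E$, where $A^0(E)$ counts the cuspidal ones.

\begin{theorem}[{\cite{Arthur13,AMR}; see \cite[\S\S4--5]{Taibi}}]\label{t:arthur}
Let $E$ have rank $n\geq1$. If $G_E=\SO_{2n}$ with $n$ odd, then $A^0(E)=0$. In all other cases the following hold.
\begin{itemize}
 \item[(i)] $H^*_{(2)}(G_E(\Z),V_E)=\bigoplus_\psi H^*_\psi$, where $\psi$ runs over the parameters for $E$ and $\dim H^*_\psi\leq2^{n+2}$.
 \item[(ii)] If $\psi$ is cuspidal, then $H^*_\psi$ is nonzero and lies in the middle degree. If moreover $G_E=\Sp_{2n}$, then each of the $2^n$ discrete series with infinitesimal character $\tau$ occurs once, and $\dim H^*_\psi=2^n$.
 \item[(iii)] If $G_E=\Sp_{2n}$ and $k_i=\tau_i+i$, then $S_{\bk}=\bigoplus_\psi S_\psi$ with $\dim S_\psi\leq1$. Equality holds when $\psi$ is cuspidal.
\end{itemize}
\end{theorem}

\begin{remark}
This is a coarse form of the multiplicity formula, and the signs in that formula will play no role. By \cite{AMR} the archimedean packets are those of Adams and Johnson \cite{AdamsJohnson}. The total cohomology of such a packet has dimension at most the Euler number of the compact dual symmetric space, which is at most $2^n$. Arthur's multiplicities are at most $2$, and at most $1$ for $\Sp_{2n}$. A cuspidal parameter has trivial component group, so all members of its archimedean packet occur, and these are discrete series.
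\end{remark}

\subsection{From Euler characteristics to the Main Theorem}
We first show that $\Pi(E)$ drops sharply on passing to the constituents of a non-cuspidal parameter.

\begin{lemma}\label{l:drop}
Let $E$ be a weight set of rank $n\geq1$.
\begin{itemize}
 \item[(i)] If $E=E'\sqcup E''$ with $E',E''$ weight sets, then $\Pi(E')\Pi(E'')\leq(C/n)^n\,\Pi(E)$.
 \item[(ii)] If $E=F[r]$ with $r\geq2$, then $\Pi(F)\leq(C/n)^n\,\Pi(E)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use two observations. First, a given positive integer is the difference of at most $|E|$ pairs in $E$. Only the differences $1,\dots,6$ give factors smaller than $1$, so any subfamily of the factors of $\Pi(E)$ has product at least $C^{-n}$. Second, if $c_1,\dots,c_l$ are distinct nonzero integers, then
\begin{equation}\label{e:distinct}
 \prod_{j=1}^l\frac{|c_j|}{2\pi}\geq\frac{l!}{(4\pi)^l}\geq\Big(\frac{l}{4\pi\ee}\Big)^l.
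\end{equation}
In both cases we will see that the factors on the left form a subfamily of those of $\Pi(E)$. The first observation then settles bounded $n$, so we may take $n$ large.

(i) By the definition of $\Pi$,
\[
 \Big(\frac{\Pi(E)}{\Pi(E')\Pi(E'')}\Big)^2=\prod_{a\in E',\,b\in E''}\frac{|a-b|}{2\pi}.
\]
Assume $|E''|\geq|E'|$, so that $|E''|\geq n$. Applying \eqref{e:distinct} for each $a$, we see that the right side is at least $(n/4\pi\ee)^{|E'||E''|}$. If $|E|=2n+1$, then $|E'||E''|\geq2n$. If $|E|=2n$, both sets have even size and $|E'||E''|\geq2(2n-2)\geq2n$. This gives (i).

(ii) Represent each factor of $\Pi(F)$ by the pair $\{w,w'\}$ with $w+w'\geq0$, and send it to $\{w+\frac{r-1}2,\,w'+\frac{r-1}2\}$. This pair has the same difference and a positive sum. We have thus embedded the factors of $\Pi(F)$ among those of $\Pi(E)$, and each pair in the image consists of the tops of two strings.

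The element $a=\max E-1$ is not the top of a string. Hence the $|E|-3$ pairs $\{a,b\}$ with $b>-a$ and $b\neq a$ are not in the image. By \eqref{e:distinct} they contribute at least $(n/C)^n$. The remaining factors outside the image contribute at least $C^{-n}$.
\end{proof}

\begin{proposition}\label{p:reduction}
Theorem~\ref{t:euler} implies that
\begin{equation}\label{e:lifts}
 A'(E)\leq(C/n)^n\,\Pi(E)
\end{equation}
for every weight set of rank $n\geq1$, and it implies the Main Theorem.
\end{proposition}

\begin{proof}
\textbf{1}. Non-cuspidal parameters. Such a parameter is either a sum of two parameters or of the form $\pi[r]$ with $r\geq2$. Therefore
\[
 A'(E)\leq\sum_{E=E'\sqcup E''}A(E')A(E'')+\sum_{E=F[r],\ r\geq2}A(F).
\]
Since $E$ and $r$ determine $F$, there are at most $2^{n+1}+2n$ terms. Suppose that $B\geq1$ and that $A(F)\leq B^{|F|}\Pi(F)$ whenever $|F|<|E|$. Lemma~\ref{l:drop} gives
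\begin{equation}\label{e:rec}
 A'(E)\leq\epsilon_n B^{|E|}\,\Pi(E),\qquad\epsilon_n=(C_1/n)^n,
\end{equation}
where $C_1$ is absolute. In particular $C_1$ does not depend on $B$.

\textbf{2}. Cuspidal parameters. By Theorem~\ref{t:arthur}(ii), they all contribute to $e_{(2)}$ with the same sign. Theorem~\ref{t:arthur}(i), Theorem~\ref{t:euler}(i) and \eqref{e:weyl} give
\[
 A^0(E)\leq C_2^n\,\Pi(E)+2^{n+2}A'(E)
\]
with an absolute $C_2\geq1$. This also holds for $\SO_{2n}$ with $n$ odd, where $A^0(E)=0$. Under the hypothesis of Step 1 we obtain
\begin{equation}\label{e:rec2}
 A(E)\leq\big(C_2^n+2^{n+3}\epsilon_nB^{|E|}\big)\,\Pi(E).
\end{equation}

\textbf{3}. Induction. We have $A(\{0\})=\Pi(\{0\})=1$. By \eqref{e:rec2} and induction on $|E|$, the ratio $A(E)/\Pi(E)$ is bounded on the weight sets of any given size. Choose $n_0$ such that $2^{n+3}\epsilon_n\leq\frac12$ for $n\geq n_0$. Then choose $B\geq2C_2$ such that
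\[
 A(E)\leq B^{|E|}\,\Pi(E)
\]
in all ranks below $n_0$. By \eqref{e:rec2} this inequality propagates to every $E$. Now \eqref{e:lifts} follows from \eqref{e:rec}.

\textbf{4}. Conclusion. Take $E=\{0\}\cup\{\pm(k_i-i)\}$. We have $\M(\bk)=2m(\Sp_{2g})\dim V_E$, so \eqref{e:weyl} and \eqref{e:lifts} give
\begin{equation}\label{e:Aprime}
 A'(E)\leq(C/g)^g\,\M(\bk).
\end{equation}
By Theorem~\ref{t:arthur}, $|e_{(2)}(\Gamma,V_E)|=2^gA^0(E)+O(2^gA'(E))$. By Theorem~\ref{t:euler}(ii), the same number is $2^g\M(\bk)(1+O((C/g)^g))$. Hence
\begin{equation}\label{e:Azero}
 A^0(E)=\M(\bk)\big(1+O((C/g)^g)\big).
\end{equation}
Finally, $A^0(E)\leq\dim S_{\bk}\leq A^0(E)+A'(E)$ by Theorem~\ref{t:arthur}(iii).
\end{proof}

\section{Euler characteristics of arithmetic groups}\label{s:2}

We recall three known formulas. They describe the inertia strata, their volumes, and the boundary.

Let $\Delta$ be an arithmetic group, and let $\chi(\Delta)\in\Q$ be its orbifold Euler characteristic. The ordinary Euler characteristic is a sum over the inertia strata.

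\begin{proposition}[\cite{Brown}]\label{p:brown}
For any finite dimensional complex representation $W$ of $\Delta$,
\[
 e(\Delta,W)=\sum_{[\gamma]}\chi(Z_\Delta(\gamma))\,\tr(\gamma^{-1}\mid W),
\]
where $[\gamma]$ runs over the finitely many conjugacy classes of elements of finite order.
\end{proposition}

Put
\[
 T(\Delta):=\sum_{[\gamma]}|\chi(Z_\Delta(\gamma))|.
\]
Then $|e(\Delta,W)|\leq T(\Delta)\dim W$, and $T$ is multiplicative in direct products.

All measures will be normalized by the \emph{trace form} $\tr(XY)$ on $N\times N$ matrices. Let $H\subset\GL_N$ be a connected reductive group over $\Q$ on whose Lie algebra this form is nondegenerate, and let $v$ be a place of $\Q$. The Haar measure $\mu_v$ on $H(\Q_v)$ is defined by giving the volume $|\det(\tr X_iX_j)|_v^{1/2}$ to the box, or to the $\Z_p$-lattice, spanned by a basis $(X_i)$ of the Lie algebra. We write $\vol(H_c)$ for the volume of the compact form $H_c\subset H(\mathbb{C})$ in the metric $-\tr X^2$.

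By the product formula, the $\mu_v$ define the Tamagawa measure. For the same reason, the product below may be computed with a Chevalley gauge form. The standard volume formulas (see \cite{Gross}) give
\begin{equation}\label{e:massvol}
 m(G)^{-1}=\vol(G_c)\prod_p\mu_p(G(\Z_p)),\qquad\mu_p(G(\Z_p))\leq1.
\end{equation}

\begin{proposition}[{\cite{Harder}, \cite[\S3]{Serre}}]\label{p:harder}
Suppose that $H$ has no nontrivial rational character, and let $\Delta\subset H(\Q)$ be arithmetic. Then $\chi(\Delta)=0$ unless $H(\R)$ has a compact maximal torus. In that case
\[
 |\chi(\Delta)|=\frac{|W_H|}{|W_K|}\cdot\frac{\mu_\infty(\Delta\backslash H(\R))}{\vol(H_c)},
\]
where $W_H$ and $W_K$ are the Weyl groups of $H$ and of a maximal compact subgroup of $H(\R)$. Moreover, $\chi(\Sp_{2n}(\Z))=\prod_{i=1}^n\zeta(1-2i)$.
\end{proposition}

For a product of real symplectic, special orthogonal and unitary groups of total rank $n$, we have $|W_H|/|W_K|\leq2^n$.

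\begin{remark}\label{r:GL}
We have $T(\GL_r(\Z))\leq C$ for all $r$. Indeed, the centralizer of a torsion element is commensurable with a product of groups $\GL_{a_d}(\Z[\zeta_d])$. Its Euler characteristic vanishes unless $a_1,a_2\leq2$, $a_3,a_4,a_6\leq1$, and all other $a_d$ are zero. So $T(\GL_r(\Z))=0$ for $r>10$.
\end{remark}

\begin{proposition}[\cite{GHM,Nair}]\label{p:boundary}
Assume that $G(\R)$ has discrete series. Then
\[
 e_{(2)}(\Gamma,V)=\sum_{P}e_c(X_P,W_P).
\]
The sum is over the $2^n$ standard parabolic subgroups $P=LU$. Here $X_P$ is the locally symmetric orbifold of $L(\Z)$, $W_P$ is a graded $L$-submodule of $H^*(\operatorname{Lie}U,V)$ with $W_G=V$, and $e_c$ is the Euler characteristic with compact supports.
\end{proposition}

This formula is obtained as follows. By \cite{Nair}, the $L^2$-cohomology is the middle weighted cohomology of the reductive Borel--Serre compactification. By \cite{GHM}, the weighted complex has cohomology sheaves $W_P$ along $X_P$. One applies these results to a neat normal subgroup of $\Gamma$ and takes invariants. There is one stratum for each standard $P$, because $G(\Z)$ acts transitively on $(G/P)(\Q)$.

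By Poincar\'e duality, $H^*_c(X_P,W)$ is dual to the cohomology of $L(\Z)$ with coefficients in $W^\vee$ twisted by the orientation character. Proposition~\ref{p:brown} therefore gives
\begin{equation}\label{e:stratum}
 |e_c(X_P,W_P)|\leq T(L(\Z))\,2^{\dim U}\dim V.
\end{equation}
For $G=\Sp_{2n}$ the orbifold $X_G$ is complex and $V$ is self-dual, so $e_c(X_G,V)=e(\Gamma,V)$.

\section{Proof of Theorem~\ref{t:euler}}\label{s:3}

Most of this section is devoted to the following estimate. It holds for all three series, with or without discrete series.

\begin{proposition}\label{p:torsion}
The non-central conjugacy classes of finite order in $\Gamma=G(\Z)$ satisfy
\[
 \sum_{[\gamma]\ \mathrm{non\text{-}central}}|\chi(Z_\Gamma(\gamma))|\leq(C/n)^n\,m(G).
\]
In particular, $T(G(\Z))\leq C^nm(G)$.
\end{proposition}

The sum is finite for each $G$, so in proving this we may assume that $n$ is large.

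\subsection{Outline of the proof}
The argument has four steps.

\textbf{(1)}. We sort the torsion elements by characteristic polynomial. In Section~\ref{s:3.2} all their numerical invariants are bounded in terms of the dimension $D$ of the conjugacy class, and we show that $D\geq2n$.

\textbf{(2)}. In Section~\ref{s:3.3} we bound the local volumes of the conjugacy class. A curvature estimate gives $(C/n)^{D/2}$ at the real place. All ramified primes together cost only $C^D$.

\textbf{(3)}. In Section~\ref{s:3.4} these bounds are assembled by a Siegel-type mass formula, which proves Proposition~\ref{p:torsion}.

\textbf{(4)}. In Section~\ref{s:3.5} we apply Proposition~\ref{p:torsion} to the Levi subgroups and conclude that the boundary is negligible.

\subsection{Invariants of a torsion element}\label{s:3.2}
Let $\gamma\in\Gamma$ be non-central of finite order $q$, with characteristic polynomial $f$ and eigenvalues $\zeta_1,\dots,\zeta_N$. Let $H$ be its connected centralizer in $G_\Q$. This group has rank $n$ and has index at most $2$ in the full centralizer. It is the direct product of the symplectic or special orthogonal groups of the $(\pm1)$-eigenspaces and of one unitary group relative to $\Q(\zeta_d)/\Q(\zeta_d)^+$ for each cyclotomic factor $\Phi_d$ of $f$ with $d\geq3$.

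The following invariants depend only on $f$:
\begin{itemize}
 \item $D=\dim G-\dim H$;
 \item $t$, the number of distinct eigenvalues;
 \item $S$, the set of primes dividing $2q$;
 \item $D'$, the number of ordered pairs $(i,j)$ with $\zeta_i\neq\zeta_j$;
 \item $D'_p$, the number of those pairs for which the order of $\zeta_i/\zeta_j$ is a power of $p$;
 \item $\delta=\prod(1-\alpha(\gamma))$, over the $D$ roots $\alpha$ with $\alpha(\gamma)\neq1$.
\end{itemize}
Note that $\sum_pD'_p\leq D'$, and that $\delta$ is a nonzero integer with $|\delta|\leq2^D$.

\begin{lemma}\label{l:numerics}
For $n\geq3$ we have
\[
 D\geq2n,\qquad D'\leq4D,\qquad Nt\leq8D,\qquad\log q\leq t,\qquad n|S|\leq8D.
\]
\end{lemma}

\begin{proof}
The root spaces outside $\operatorname{Lie}H$ generate a nonzero ideal of the simple Lie algebra $\fg$, hence all of $\fg$. The corresponding roots therefore span a space of dimension $n$. They come in opposite pairs, so $D\geq2n$.

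The description of $H$ gives $2D=D'\pm\#\{i:\zeta_i\neq\pm1\}$, with the plus sign for $\Sp_{2n}$. Thus $D'\leq2D+N\leq4D$. Each eigenvalue differs from at least $t-1$ others, and $t\geq2$. Hence $Nt\leq2N(t-1)\leq2D'\leq8D$.

Since $\log d\leq\varphi(d)$ for all $d$, we have $\log q\leq\sum_{\Phi_d\mid f}\varphi(d)=t$. It follows that $|S|\leq t+1\leq2t$, and $n|S|\leq Nt$.
\end{proof}

\subsection{Local volumes}\label{s:3.3}
The element $\gamma$ is conjugate in $G(\mathbb{C})$ to an element of $G_c$, so we may regard $H_c$ as a subgroup of $G_c$.

\begin{lemma}\label{l:real}
$\vol(G_c)/\vol(H_c)\leq(C/n)^{D/2}$.
\end{lemma}

\begin{proof}
The left side is the volume of the normal homogeneous space $G_c/H_c$. Its Ricci tensor is at least $-\frac14$ times the Killing form of $G_c$; see \cite[Chapter~7]{Besse}. The Killing form is $(N\pm2)\tr(XY)$, so in our metric the Ricci curvature is at least $(N-2)/4$. By Bishop's inequality, the volume is at most that of a round $D$-sphere of squared radius $4(D-1)/(N-2)$. The unit $D$-sphere has volume at most $(C/D)^{D/2}$.
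\end{proof}

Let $\cC_f\subset G_\Q$ be the variety of semisimple elements with characteristic polynomial $f$. It is closed and smooth of dimension $D$, being the union of at most two geometric conjugacy classes. Write $\cC_f(\Z_p)=\cC_f(\Q_p)\cap G(\Z_p)$.

For $x\in\cC_f(\Q_p)$, let $\fg_x$ be the centralizer of $x$ in $\fg$. The action of $G$ identifies the tangent space at $x$ with the orthogonal complement $\fg_x^\perp$. The trace form on $\fg_x^\perp$ thus defines a measure $\mu_p$ on $\cC_f(\Q_p)$. On each $G(\Q_p)$-orbit it is the quotient of the Haar measures of Section~\ref{s:2}.

A smooth subvariety $Z$ of the space of matrices carries a second measure, the \emph{canonical measure} $\sigma$. It gives volume $1$ to each tangent lattice $T_xZ\cap M_N(\Z_p)$. The next lemma is a simple version of the bound of \cite{Oesterle}.

\begin{lemma}\label{l:crofton}
Let $Z\subset M_N$ be a smooth closed subvariety over $\Q_p$ of pure dimension $h$. Suppose that its intersection with any affine subspace has at most $b$ isolated geometric points. Then $\sigma(Z(\Z_p))\leq4b$.
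\end{lemma}

\begin{proof}
Choose a linear map $\lambda:M_N(\Z_p)\to\Z_p^h$ at random with respect to Haar measure. It restricts to an isomorphism on a given tangent lattice with probability $\prod_{i=1}^h(1-p^{-i})>\frac14$. Hence for some $\lambda$ this happens on a subset of measure at least $\frac14\sigma(Z(\Z_p))$. On this subset $\lambda$ is \'etale and locally preserves the measure. Its points are isolated in the fibres of $\lambda$, so the subset has measure at most $b$.
\end{proof}

If we applied this to $\cC_f$ itself, we would lose a factor $C^D$ at every prime of $S$, which is too much. We apply it only to the $p$-primary part of the conjugacy class.

\begin{lemma}\label{l:padic}
For every prime $p$,
\[
 \mu_p(\cC_f(\Z_p))\leq2^{n+3}\,16^{D'_p}\,|\delta|_p^{-1}.
\]
\end{lemma}

\begin{proof}
Write $q=p^vq'$ with $p\nmid q'$. Choose an integer $a$ with $a\equiv0\pmod{p^v}$ and $a\equiv1\pmod{q'}$. The map $x\mapsto y=x^a$ is an equivariant submersion $\cC_f\to\cC_{f'}$, where $f'$ is the characteristic polynomial of $\gamma^a$. It preserves integral points. Let $\cF_y$ be the fibre over $y$. In the orthogonal decomposition
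\[
 \fg_x^\perp=\fg_y^\perp\oplus\mathfrak{q},\qquad\mathfrak{q}=\fg_y\cap\fg_x^\perp,
\]
the second summand is tangent to $\cF_y$. So $\mu_p$ is the integral, over $\cC_{f'}(\Q_p)$, of the measures $\mu_p$ on the fibres defined by the trace form on $\mathfrak{q}$.

\textbf{1}. Comparison of measures. An element $Y\in\mathfrak{q}$ corresponds to the tangent vector $Yx-xY=((1-\Ad x)Y)\,x$. Multiplication by $x\in\GL_N(\Z_p)$ preserves $M_N(\Z_p)$. The lattice $\mathfrak{q}\cap M_N(\Z_p)$ has volume at most $1$, since the trace form is integral on it. Hence on $\cF_y(\Z_p)$
\[
 \mu_p\leq|\det(1-\Ad x\mid\mathfrak{q})|_p^{-1}\,\sigma\leq|\delta|_p^{-1}\,\sigma.
\]
The same argument gives $\mu_p\leq\sigma$ on $\cC_{f'}(\Z_p)$, because the eigenvalues of $1-\Ad y$ on $\fg_y^\perp$ are units.

\textbf{2}. The base. Since $p\nmid q'$, the subscheme $\{y^{q'}=1\}$ of $G$ is smooth over $\Z_p$, and the multiplicities of the eigenvalues are locally constant on it. Thus $\cC_{f'}$ has a smooth model, and
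\[
 \sigma(\cC_{f'}(\Z_p))=p^{-\dim\cC_{f'}}\,|\cC_{f'}(\F_p)|.
\]
The special fibre consists of at most two geometric semisimple classes. By Lang's theorem, the number of points of a class defined over $\F_p$ is an average of ratios $|G(\F_p)|/|H'(\F_p)|$, where $H'$ runs over forms of the connected centralizer. These groups are reductive of rank $n$, so $|H'(\F_p)|\geq(1-1/p)^np^{\dim H'}$. Also $|G(\F_p)|\leq p^{\dim G}$. Therefore $\mu_p(\cC_{f'}(\Z_p))\leq2^{n+1}$.

\textbf{3}. The fibres. We work over $\overline{\Q}_p$. Let $\xi$ be an eigenvalue of $y$, with eigenspace of dimension $N_\xi$. Every $x\in\cF_y$ preserves this eigenspace, and its eigenvalues there are the $\zeta_i$ with $\zeta_i^a=\xi$. Let $\eta_\xi$ be one of them of largest multiplicity, and let $s_\xi$ be the number of the others, counted with multiplicity. Each of the $N_\xi$ eigenvalues differs from at least $s_\xi$ of them, and their ratios have $p$-power order. Hence
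\[
 \sum_\xi N_\xi s_\xi\leq D'_p.
\]

An $N_\xi\times N_\xi$ matrix is semisimple with these eigenvalues if and only if it has the form $\eta_\xi+A_\xi B_\xi$, where $A_\xi$ is $N_\xi\times s_\xi$, $B_\xi$ is $s_\xi\times N_\xi$, and
\[
 B_\xi A_\xi=\operatorname{diag}(\zeta_i-\eta_\xi)
\]
is the invertible diagonal matrix formed from the other eigenvalues. The condition that $x$ preserve the symplectic or quadratic form has degree $4$ in the entries of the $A_\xi$ and $B_\xi$. The determinant of $x$ is already fixed by $f$.

It follows that the intersection of $\cF_y$ with an affine subspace is the image of an affine variety in at most $2D'_p$ variables, defined by equations of degree at most $4$. By B\'ezout's inequality \cite{Heintz}, such a variety has at most $4^{2D'_p}$ irreducible components. Its image has at most that many isolated points. Lemma~\ref{l:crofton} and Step 1 give
\[
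 \mu_p(\cF_y(\Z_p))\leq4\cdot16^{D'_p}\,|\delta|_p^{-1}.
\]
Integrating over the base proves the lemma.
\end{proof}

By Lemma~\ref{l:numerics} and the product formula, we conclude that
\begin{equation}\label{e:ramified}
 \prod_{p\in S}2\mu_p(\cC_f(\Z_p))\leq2^{(n+4)|S|}\,16^{D'}\,|\delta|\leq C^D.
\end{equation}

\subsection{The mass of an inertia stratum}\label{s:3.4}
Put $K_p=G(\Z_p)$, $K=\prod_pK_p$, and
\[
 Y_p=\{y\in G(\Q_p):y^{-1}\gamma y\in K_p\}.
\]

Suppose that $p\notin S$. Then $\Z_p[\gamma]$ is \'etale over $\Z_p$. A self-dual $\gamma$-stable lattice therefore splits into self-dual symplectic, quadratic and unramified hermitian lattices. Such lattices are unique up to isometries of the ambient spaces, and the nonzero quadratic ones admit a reflection. Hence
\begin{equation}\label{e:unram}
 Y_p=H(\Q_p)K_p\qquad(p\notin S).
\end{equation}
At these primes $H$ has a reductive model, and the trace form is unimodular on its Lie algebra. So $\mu_p(H(\Z_p))=p^{-\dim H}|H(\F_p)|$.

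Let $\nu$ be the Haar measure on $H(\A_f)$ which is $\mu_p$ for $p\in S$ and gives volume $1$ to $H(\Z_p)$ for $p\notin S$.

One convention is needed. If a $(\pm1)$-eigenspace is a hyperbolic quadratic plane over $\Q$, then $H$ has a factor $\mathbb{G}_m$. There are at most two such factors. For each of them we divide $H(\R)$ and $H(\A)$ by $\R_{>0}$, without changing the notation, and we use the counting measure on $\R^\times/\R_{>0}$. Proposition~\ref{p:harder}, applied to the product of the other factors, then gives
\begin{equation}\label{e:GB}
 |\chi(\Delta)|\leq C\,2^n\,\frac{\mu_\infty(\Delta\backslash H(\R))}{\vol(H_c)}
\end{equation}
for every arithmetic subgroup $\Delta$ of $H$. We may assume that the other factors have compact maximal tori over $\R$, since otherwise $\chi(\Delta)=0$.

\begin{lemma}\label{l:tamagawa}
The volume of $H(\Q)\backslash H(\A)$ for $\mu_\infty\times\nu$ is at most $C^D$.
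\end{lemma}

\begin{proof}
The volume is a product over the factors of $H$, and a factor $\mathbb{G}_m$ contributes at most $1$. Let $H_1$ be the product of the other factors. Each of them has Tamagawa number at most $2$ \cite{Weil}. So $H_1$ contributes at most
\[
 2^n\prod_{p\notin S}\frac{p^{\dim H_1}}{|H_1(\F_p)|}.
\]
By the formulas for the orders of the finite classical groups, the Euler product is a product of at most $n$ values $L(j,\omega)$. Here $j\geq1$ and $\omega$ is a Dirichlet character modulo $8q$.

The values with $j\geq2$ have absolute value at most $\zeta(2)$. Those with $j=1$ come from the centre of $H_1$. There are at most $t$ of them, and their characters are not principal. Each of them satisfies $|L(1,\omega)|\leq2+\log8q\leq N+5$. The volume is therefore at most $C^n(N+5)^t\leq C^{n+Nt}$, and Lemma~\ref{l:numerics} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:torsion}]
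We first sum over the $\Gamma$-classes inside the $G(\Q)$-class of $\gamma$. Let
\[
 Y=\{y\in G(\A_f):y^{-1}\gamma y\in K\},\qquad\Delta_y=H(\Q)\cap yKy^{-1}.
\]
Each of these $\Gamma$-classes has a representative $\gamma'=y^{-1}\gamma y$ with $y\in G(\Q)\cap Y$. Distinct classes give distinct double cosets in $H(\Q)\backslash Y/K$. The group $y^{-1}\Delta_yy$ has finite index in $Z_\Gamma(\gamma')$, so $|\chi(Z_\Gamma(\gamma'))|\leq|\chi(\Delta_y)|$. The usual unfolding gives
\[
\begin{split}
 &\sum_{y\in H(\Q)\backslash Y/K}\mu_\infty(\Delta_y\backslash H(\R))\\
 &\qquad=\vol(H(\Q)\backslash H(\A))\sum_{y\in H(\A_f)\backslash Y/K}\frac{1}{\nu(H(\A_f)\cap yKy^{-1})}.
\end{split}
\]
By \eqref{e:unram}, the last sum equals $\prod_{p\in S}\mu_p(H(\Q_p)\backslash Y_p)/\mu_p(K_p)$.

Let $\cO_p(\gamma)$ be the intersection of $K_p$ with the $G(\Q_p)$-class of $\gamma$. The map $H(\Q_p)\backslash Y_p\to\cO_p(\gamma)$ has degree at most $2$ and locally preserves $\mu_p$. By \eqref{e:GB} and Lemma~\ref{l:tamagawa}, the rational class of $\gamma$ contributes at most
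\begin{equation}\label{e:oneclass}
 \frac{C^D}{\vol(H_c)}\prod_{p\in S}\frac{2\mu_p(\cO_p(\gamma))}{\mu_p(K_p)}.
\end{equation}

Next we sum over the rational classes which meet $\Gamma$ and have characteristic polynomial $f$. Up to conjugation by the full isometry group, such a class is determined by the forms on its isotypic components. These forms have self-dual lattices outside $S$. In particular, the discriminants of the quadratic components are determined by their signs and their valuations at $S$. By the theorems of Hasse--Minkowski and Landherr, the forms are determined by their signatures and their localizations at $S$.

There are at most $2^N$ choices of signatures. A class for the full isometry group splits into at most two classes for $G(\Q)$. Hence each tuple $(\cO_p(\gamma))_{p\in S}$ comes from at most $2^{N+1}$ rational classes. For a given $p$, the distinct sets $\cO_p(\gamma)$ are disjoint subsets of $\cC_f(\Z_p)$.

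Let $T_f$ be the total contribution of the polynomial $f$. Summing \eqref{e:oneclass} and using \eqref{e:massvol}, we find
\[
 \frac{T_f}{m(G)}\leq C^D\,\frac{\vol(G_c)}{\vol(H_c)}\prod_{p\in S}2\mu_p(\cC_f(\Z_p))\leq\Big(\frac Cn\Big)^{D/2}.
\]
The second inequality follows from Lemma~\ref{l:real} and \eqref{e:ramified}. Since $D\geq2n$, the right side is at most $(C/n)^n$ for large $n$.

Finally, the products of cyclotomic polynomials are counted by the series $\prod_d(1-z^{\varphi(d)})^{-1}$, which converges for $|z|<1$. So there are at most $C^n$ polynomials $f$. This proves the first assertion.

The centre of $\Gamma$ has at most two elements. By Proposition~\ref{p:harder} and \eqref{e:massvol}, each contributes $|\chi(\Gamma)|\leq2^{n+1}m(G)$. This gives the second assertion.
\end{proof}

\subsection{The boundary}\label{s:3.5}

\begin{lemma}\label{l:boundary}
The terms with $P\neq G$ in Proposition~\ref{p:boundary} satisfy
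\[
 \sum_{P\neq G}|e_c(X_P,W_P)|\leq(C/n)^n\,m(G)\dim V.
\]
\end{lemma}

\begin{proof}
For bounded $n$ this follows from \eqref{e:stratum}, so let $n$ be large. The Levi subgroup of $P$ is $L=\GL_{r_1}\times\dots\times\GL_{r_s}\times G'$. Here $G'$ belongs to the same series as $G$ and has rank $n-r$, with $r=\sum r_i\geq1$. By Remark~\ref{r:GL} and Proposition~\ref{p:torsion},
\[
 T(L(\Z))\leq C^n\,m(G').
\]

Put $u=l_{n-r+1}+\dots+l_n$. This is the number of positive roots of $G$ which are not roots of $G'$, so $\dim U\leq u$. Moreover $u\geq2n-2$ and $u/r\geq n-1$. From $l!\geq(l/\ee)^l$ and the convexity of $l\log l$ we get
\[
 \prod_{j>n-r}\frac{l_j!}{(2\pi)^{l_j}}\geq\Big(\frac{u}{2\pi\ee\,r}\Big)^u\geq\Big(\frac{n-1}{2\pi\ee}\Big)^u.
\]
By \eqref{e:mass}, $m(G')\leq C^n(C/n)^u\,m(G)$. Now \eqref{e:stratum} gives
\[
 |e_c(X_P,W_P)|\leq C^n(C/n)^u\,m(G)\dim V.
\]
We have $u\geq n$, and there are fewer than $2^n$ terms.
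\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:euler}]
By Proposition~\ref{p:boundary} and Lemma~\ref{l:boundary},
\[
 |e_{(2)}(\Gamma,V)-e_c(X_G,V)|\leq(C/n)^n\,m(G)\dim V.
\]
Also $|e_c(X_G,V)|\leq T(\Gamma)\dim V$ by \eqref{e:stratum}. Part (i) follows from Proposition~\ref{p:torsion}.

In part (ii) we have $e_c(X_G,V)=e(\Gamma,V)$. In Proposition~\ref{p:brown}, the elements $\pm1$ contribute $2\chi(\Gamma)\dim V$, and $\chi(\Gamma)=\prod_{i=1}^n\zeta(1-2i)$ has absolute value $2^nm(G)$. By Proposition~\ref{p:torsion}, the other elements contribute at most $(C/n)^nm(G)\dim V$ in absolute value.
\end{proof}

Together with Proposition~\ref{p:reduction}, this proves the Main Theorem.

\section{Hodge numbers and the geometric genus of $\Ag$}\label{s:4}

We now take the trivial local system, so that $E=\{-g,\dots,g\}$ and $\bk=(g+1,\dots,g+1)$. Put
\[
 d=\dim\Ag=\frac{g(g+1)}2,\qquad\M=2^{1-g}\prod_{i=1}^g|\zeta(1-2i)|.
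\]

\subsection{$L^2$ Hodge numbers}
For $0\leq p\leq d$, let $c_g(p)\geq1$ be the number of subsets of $\{1,\dots,g\}$ with sum $p$.

\begin{corollary}\label{c:hodge}
Uniformly in $0\leq p\leq d$,
\[
 h^{p,d-p}_{(2)}(\Ag)=\big(c_g(p)+O((C/g)^g)\big)\,\M.
\]
Outside the middle degree,
\[
 \sum_{i\neq d}\dim H^i_{(2)}(\Ag)\leq(C/g)^g\,\M.
\]
\end{corollary}

\begin{proof}
By \eqref{e:Aprime} and Theorem~\ref{t:arthur}(i), the non-cuspidal parameters contribute a space of total dimension at most $(C/g)^g\M$. A cuspidal parameter contributes one class of degree $d$ for each of the $2^g$ discrete series.

These representations are indexed by the cosets of the symmetric group in the Weyl group of $\Sp_{2g}$. The coset whose minimal representative has length $p$ gives a class of type $(p,d-p)$; see \cite{VZ}. The generating function of these lengths is $\prod_{i=1}^g(1+z^i)$. It remains to apply \eqref{e:Azero}.
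\end{proof}

\subsection{Geometric and arithmetic genus}
Let $\widetilde{\mathcal{A}}_g$ be a smooth projective variety birational to the coarse moduli space.

\begin{corollary}
The geometric genus $p_g(\widetilde{\mathcal{A}}_g)$ and the number $(-1)^d\chi(\widetilde{\mathcal{A}}_g,\cO)$ are both equal to
\[
 2^{1-g}\prod_{i=1}^g|\zeta(1-2i)|\cdot\big(1+O((C/g)^g)\big).
\]
\end{corollary}

\begin{proof}
A holomorphic form of top degree on a Zariski open subset of $\widetilde{\mathcal{A}}_g$ extends if and only if it is square integrable. The square integrable invariant forms of top degree on the Siegel space are given by the cusp forms of weight $g+1$. Hence $p_g=\dim S_{g+1}$, as in \cite{Freitag}, and the Main Theorem applies.

Let $\alpha$ be a holomorphic $p$-form on $\widetilde{\mathcal{A}}_g$. It pulls back to a holomorphic form on a smooth toroidal compactification of a neat cover of $\Ag$. There the invariant K\"ahler form $\omega$ has Poincar\'e growth \cite{Mumford}, so $\alpha\wedge\bar\alpha\wedge\omega^{d-p}$ is integrable. Thus $\alpha$ is a square integrable harmonic form, and
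\[
 h^{p,0}(\widetilde{\mathcal{A}}_g)\leq\dim H^p_{(2)}(\Ag).
\]
By Corollary~\ref{c:hodge}, the terms with $p<d$ in $\chi(\widetilde{\mathcal{A}}_g,\cO)=\sum_p(-1)^ph^{p,0}$ contribute at most $(C/g)^g\M$ in absolute value.
\end{proof}

\end{document}
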